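\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Herm}{Herm}

\title{Positive double points of spheres in $\CP^2\#\CP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smoothly immersed $2$-sphere representing a class $\xi$ in $\CP^2\#\CP^2$ has at least $(\xi\cdot\xi-49)/4$ positive double points, however many negative ones it has. Nodal rational curves show that $\xi\cdot\xi/2$ always suffice. The bound holds for every class, although it fails topologically and the usual gauge-theoretic invariants of the manifold vanish. The proof uses $U(2)$ monopoles with two spinors, with an added term that keeps the spinors bounded.
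\end{abstract}

\maketitle

\section{Introduction}

A homology class of large positive square in a smooth $4$-manifold is expected to have only complicated representatives. For algebraic surfaces this is well understood. Kronheimer \cite{K} found an obstruction to removing the positive double points of an immersed surface, and deduced that many algebraic curves minimize genus. The Seiberg--Witten equations then gave the Thom conjecture \cite{KM}, its version for immersed spheres \cite{FS}, and its symplectic generalization \cite{OS}. All of these results need a non-zero invariant of the ambient manifold, so they say nothing about a connected sum of two or more copies of $\CP^2$. For such manifolds one might hope for the following.

\begin{conjecture}\label{conj}
Let $X$ be a closed, oriented, smooth $4$-manifold with $H_1(X;\Z)=0$ and positive definite intersection form. There is a constant $C$ such that, if $\xi$ is represented by a connected, immersed surface of genus $g$ with normal crossings, $p$ of them positive, then $\xi\cdot\xi\le 4(g+p)+C$.
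\end{conjecture}

When $\xi$ is divisible by $2$, the inequality follows from the theorem of Rokhlin and Hsiang--Szczarba \cite{R,HS}, after smoothing the positive double points and blowing up the negative ones. Their argument uses a branched cover, which a primitive class does not provide. Indeed, every primitive, non-characteristic class in $\CP^2\#\CP^2$ is carried by a locally flat embedded sphere \cite{LW}. Strle \cite{S} obtained smooth bounds for configurations of $b^+$ disjoint surfaces, and constructions of surfaces of small genus are given in \cite{MMRS}; see \cite{DL} for a survey. We know of no published lower bound, growing with $\xi\cdot\xi$, for a single surface in a general primitive class. Our result is the case $b_2=2$, $g=0$ of the conjecture.

\begin{theorem}\label{main}
Let $X$ be $\CP^2\#\CP^2$, or any closed, oriented, smooth $4$-manifold with the same intersection form and $H_1(X;\Z)=0$. If $\xi\in H_2(X;\Z)$ is represented by an immersed sphere with normal crossings, having $p$ positive double points and any number of negative ones, then
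\[
\xi\cdot\xi\le 4p+49 .
\]
\end{theorem}

A connected sum of two nodal rational curves represents $\xi$ with at most $\xi\cdot\xi/2$ double points. The least possible number $p(\xi)$ of positive double points therefore satisfies
\[
\tfrac14(\xi\cdot\xi-49)\le p(\xi)\le\tfrac12\,\xi\cdot\xi
\]
for every $\xi$. Thus the analogue of the immersed Thom conjecture holds in $\CP^2\#\CP^2$, asymptotically, to within a factor of two. We do not remove this factor. Nor do we prove Conjecture~\ref{conj} for $g>0$ or for $b_2>2$; in particular, the minimal genus problem for $\CP^2\#\CP^2$ stays open.

The proof has two stages. The first concerns a closed manifold $Z$ with $b^+=1$, and its Seiberg--Witten invariants in the chamber of large perturbations. We show that if a class has a non-zero invariant and a moduli space of positive dimension, then a second class with non-zero invariant lies behind it in the light cone (Proposition~\ref{descent}). In the second stage, a sphere which violates Theorem~\ref{main} is blown up until it is embedded with square $1$, and is then split off, leaving such a manifold $Z$. Wall-crossing supplies a class with non-zero invariant, and the first stage makes it descend to one of a few exceptional classes. An estimate in the lattice shows that these are too far away.

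Most of the framework is borrowed. The blowing up of double points comes from \cite{K,FS}. Relating abelian invariants through a circle action on non-abelian monopoles is the idea of Pidstrigach and Tyurin \cite{PT}, developed by Feehan and Leness \cite{FL}. Our moduli space imitates a Quot scheme of rank-two subsheaves of $\mathcal O^2$ on an algebraic surface; for torus localization on Quot schemes of surfaces, see \cite{OP}. Equations with several spinors normally admit sequences of solutions with unbounded spinor \cite{HW,T}, and the main point of \S2 is a zeroth-order term which prevents this. Proposition~\ref{descent} is a counterpart, for $b^+=1$, of the simple type theorem of He, Li and Wang \cite{HLW}. We do not use their theorem. We know its statement but not its proof, so the methods may overlap.

\section{Descent for Seiberg--Witten classes}

Let $Z$ be a closed, connected, oriented, smooth $4$-manifold with $H_1(Z;\Z)=0$ and $b^+=1$. We identify spin$^c$ structures with characteristic classes $c$, and put
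\[
k(c)=\tfrac18\bigl(c^2-\sigma(Z)\bigr)-1 .
\]
The Dirac operator has index $k(c)+1$, and the Seiberg--Witten moduli space has dimension $2k(c)$. Fix a real-analytic metric and a non-zero self-dual harmonic form $\omega$. The zero set of $\omega$ has measure zero. Call a class $y$ \emph{forward} if $y^2\ge0$ and $y\cdot\omega>0$.

Fix $c$, with spinor bundles $S^\pm$ and a spin$^c$ connection. Let $\mathfrak h$ be the bundle of traceless Hermitian endomorphisms of $S^+$. For a unitary connection $A$ on an auxiliary bundle $E$ we have
\[
D_A^*D_A=\nabla_A^*\nabla_A+R+\Theta_A ,
\]
where $R$ is a fixed endomorphism of $S^+$ and $\Theta_A\in\Gamma(\mathfrak h\otimes\Herm E)$ is the Clifford action of $F_A^+$. Let $\Omega\in\Gamma(\mathfrak h)$ be a real multiple of the Clifford action of $i\omega$, with $\|\Omega\|=1$. (Unmarked norms are $L^2$ norms.) Choose its sign so that $\int\langle\Omega,\Theta_A\rangle=-\kappa\,y\cdot\omega$, with $\kappa>0$, on a line bundle of class $y$. On such a line bundle, the equations
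\[
D_A\phi=0,\qquad \Theta_A=(\phi\phi^*)_0-r\Omega
\]
are perturbed Seiberg--Witten equations for $c+2y$, and the wall is at $r=\kappa\,y\cdot\omega$. We write $\SW(c+2y)$ for the integer invariant in the chamber $r>\kappa\,y\cdot\omega$. It is zero if $k(c+2y)<0$. We use three known facts.
\begin{enumerate}
\item[(A)] If $k(c)\ge0$, then $\SW(c)\ne0$ or $\SW(-c)\ne0$. This follows from conjugation symmetry and the wall-crossing formula \cite{KM,M}.
\item[(B)] The numbers $c\cdot\omega$ with $\SW(c)\neq0$ are bounded below. One value of $r$ serves for all classes with $c\cdot\omega\le0$, so this is the usual finiteness theorem \cite{M}.
\item[(C)] If $\Sigma$ is the class of an embedded sphere with $\Sigma^2<0$, and if $k(c)\ge0$ and $c\cdot\Sigma\ge-\Sigma^2$, then $\SW(c+2\Sigma)=\pm\SW(c)$. This is the relation of Fintushel and Stern \cite{FS}. For $b^+=1$ it holds in a common chamber perpendicular to $\Sigma$ (see \cite{OS}), and the chamber of large $r$ is one of these.
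\end{enumerate}

\begin{proposition}\label{descent}
If $\SW(c)\ne0$ and $k(c)>0$, then $\SW(c-2y)\neq0$ for some forward class $y\in H^2(Z;\Z)$.
\end{proposition}

The proof occupies the rest of this section. Write $k=k(c)>0$, and suppose that $\SW(c-2y)=0$ for all forward $y$. We shall deduce that $\SW(c)=0$.

\subsection*{The equations}
For $l\ge0$, let $E=E_l$ be the Hermitian bundle of rank two with $c_1=0$ and $c_2=-l$. A configuration of \emph{level} $l$ is a unitary connection $A$ on $E$, with no condition on its determinant, together with a pair $\Phi=(\phi_1,\phi_2)$ of sections of $S^+\otimes E$. The gauge group is the full unitary group of $E$. Let $\mu$ be the component of $\phi_1\phi_1^*+\phi_2\phi_2^*$ in $\mathfrak h\otimes\Herm E$, and let $H\in\Herm E$ be the trace of the same expression over $S^+$. Put $H^\sharp=|\Phi|^2-H$. The equations are $\cE(A,\Phi)=0$, where
\[
\cE(A,\Phi)=\bigl(D_A\Phi,\ \Theta_A-\mu+\Omega\otimes(r+\varepsilon H^\sharp)\bigr).
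\]
Their index, modulo gauge, is
\begin{equation}\label{index}
4\bigl(2(k+1)+l\bigr)+(-8l-8)=8k-4l .
\end{equation}
We write $\tr\mu\in\mathfrak h$ for the trace over $E$, so that $|\tr\mu|\le\sqrt2\,|\mu|$.

\begin{lemma}\label{algebra}
{\rm(a)} There is a constant $C_0$ such that $|\langle\eta\otimes H^\sharp,\mu\rangle|\le C_0|\eta|\,|\mu|^2$ for all $\eta\in\mathfrak h$ and all $\Phi$.

{\rm(b)} If $\det H=0$, or if one of the $\phi_i$ is zero, then $|\tr\mu|\le|\mu|$.
\end{lemma}

\begin{proof}
Write $\Phi=s_1v_1\otimes e_1+s_2v_2\otimes e_2$, with $s_1\ge s_2\ge0$, the $e_i$ orthonormal in $E$, and the $v_i$ orthonormal in $\operatorname{Hom}(\C^2,S^+)$. Then $\mu_{ij}=s_is_j(v_iv_j^*)_0$ and $H^\sharp=\operatorname{diag}(s_2^2,s_1^2)$. So the left side of (a) is at most $2s_1^2s_2^2|\eta|$, while
\[
|\mu|^2\ge s_1^2s_2^2\bigl(|(v_1v_1^*)_0|^2+|(v_1v_2^*)_0|^2\bigr).
\]
The last factor never vanishes: if $(v_1v_1^*)_0=0$, then $v_1$ is invertible, and $v_1v_2^*$ is non-zero and traceless. By compactness this factor has a positive lower bound, which proves (a).

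If $\det H=0$, then $\mu_{22}=0$. If one $\phi_i$ is zero, we may take $v_1,v_2$ to be an orthonormal basis of $S^+$, and then $(v_2v_2^*)_0=-(v_1v_1^*)_0$. In both cases $\langle\mu_{11},\mu_{22}\rangle\le0$, which gives (b).
\end{proof}

Fix $\varepsilon>0$ with $\varepsilon C_0\sup|\Omega|\le\frac14$. Call a configuration \emph{full} if neither $\phi_i$ is identically zero and $H$ is invertible somewhere.

\begin{lemma}\label{bound}
For $r$ sufficiently large, every solution of $\cE=0$ is full, and $\|\Phi\|$ has a bound independent of the solution and its level.
\end{lemma}

\begin{proof}
Put $I=\int\langle\Omega,\tr\mu\rangle$. Pair the trace of the curvature equation with $\Omega$. Since $c_1(E)=0$, this gives
\begin{equation}\label{trace}
I=2r+\varepsilon\int|\Omega|^2|\Phi|^2 .
\end{equation}
The Weitzenb\"ock formula and Lemma~\ref{algebra}(a) give
\begin{equation}\label{weitz}
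\|\nabla_A\Phi\|^2+\tfrac34\|\mu\|^2\le rI+C_1\|\Phi\|^2,\qquad C_1=\sup|R| .
\end{equation}
Because $\Omega\ne0$ almost everywhere, Rellich's lemma provides a constant $C_2$ with
\[
(C_1+1)\|f\|^2\le\|df\|^2+C_2\int|\Omega|^2f^2
\]
for all functions $f$. Take $f=|\Phi|$, and use Kato's inequality and \eqref{trace}. We obtain
\[
\|\Phi\|^2+\tfrac34\|\mu\|^2\le(r+C_2/\varepsilon)\,I .
\]
As $I\le\sqrt2\,\|\mu\|$, this bounds $\|\Phi\|$. If the solution is not full, then $I\le\|\mu\|$ by Lemma~\ref{algebra}(b), and so $2r\le I\le\frac43(r+C_2/\varepsilon)$. This is false for large $r$.
\end{proof}

\subsection*{Perturbations and compactness}
We take configurations of class $L^2_4$. Choose smooth sections $\sigma_j$ $(j\ge1)$ of $(S^+)^*$ which span a $C^0$-dense subspace and satisfy $\|\sigma_j\|_{C^5}\le2^{-j}$. The sections
\[
w_{ij}=(\nabla_A^*\nabla_A+1)^{-1}\sigma_j(\phi_i)
\]
of $E$ define a map $w$ to $E$ from the trivial bundle with fibre $U=\ell^2\oplus\ell^2$.

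For a full configuration, $w$ is surjective at every point. To see this, suppose that $e\in E_x$ is orthogonal to all $w_{ij}(x)$, and let $G$ solve $(\nabla_A^*\nabla_A+1)G=e\delta_x$. Then $G$ is $L^2$-orthogonal to every $\sigma_j(\phi_i)$, so it vanishes on the open set where $H$ is invertible. Unique continuation gives $G=0$, and hence $e=0$.

The gauge-invariant quantity
\[
\iota(A,\Phi)=\bigl(\|\Phi\|^2,\ w^*w,\ w^*\nabla_Aw,\ w^*\Phi\bigr)
\]
lies in a Hilbert space $\cH$ which does not depend on the level; we use $L^2$ norms on the last three entries. A full configuration is determined up to isomorphism by $\iota$, since these entries recover, in turn, the Hermitian bundle, the connection and the spinors. Fullness can be read from the last entry and is an open condition in $\cH$. From now on we regard the gauge classes of full configurations, of all levels, as points of $\cH$.

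Let $\cK$ be the Hilbert space of pairs $q=(q',q'')$ of $L^2_4$ sections of $S^-\otimes U\otimes\C^2$ and of $\mathfrak h\otimes\Herm U$, with the Hilbert--Schmidt norm on $\Herm U$. The perturbed equations are
\begin{equation}\label{pert}
\cE(A,\Phi)=w\cdot q,\qquad w\cdot q=(wq',\,wq''w^*).
\end{equation}
The right side changes the linearization by a compact operator. At a full configuration, $w^\dagger=w^*(ww^*)^{-1}$ is a right inverse to $w$. So $w\cdot q$ can be any $L^2_4$ section of the target bundle.

\begin{lemma}\label{compact}
Let $(A_n,\Phi_n)$ solve \eqref{pert} with $q=q_n$, where $q_n\to q$ in $\cK$ and $\|\Phi_n\|$ is bounded. After passing to a subsequence, the level is a constant $l$, and $\iota(A_n,\Phi_n)\to\iota(A,\Phi)$ for a solution $(A,\Phi)$ of \eqref{pert} of level $l'\ge l$. If $l'=l$, the convergence is in $L^2_4$ modulo gauge.
\end{lemma}

\begin{proof}
We omit the index $n$. Kato's inequality gives $|w|\le C(\Delta+1)^{-1}|\Phi|$, so $w$ is bounded in $L^8$. By Lemma~\ref{algebra}(a),
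\[
\langle\Theta_A\Phi,\Phi\rangle\ge-C(1+|w|^2)|\Phi|^2 .
\]
The Weitzenb\"ock formula now gives $\|\nabla_A\Phi\|^2\le C+C\|\Phi\|_{L^4}$. Hence $\nabla_A\Phi$ is bounded in $L^2$, and $\Phi$ in $L^4$, and then $w$ and $D_A\Phi$ in $L^\infty$. Pairing the Weitzenb\"ock formula with $|\Phi|^{2s}\Phi$, for $s\ge0$, gives
\[
\int|\Phi|^{2s}\bigl|d|\Phi|\bigr|^2\le C\int\bigl(|\Phi|^{2s}+|\Phi|^{2s+2}\bigr).
\]
Moser iteration bounds $\Phi$ in $L^\infty$, and so $F_A^+$ is bounded in $L^\infty$. The identity
\begin{equation}\label{cw}
\|F_A^-\|^2=\|F_A^+\|^2-8\pi^2l
\end{equation}
bounds both $l$ and $\|F_A\|$.

The triple $(A,\Phi,w)$ satisfies a local system which is elliptic in Coulomb gauge. By Uhlenbeck's theorem \cite{U1}, as in \cite[\S4.4]{DK}, a subsequence converges modulo gauge away from the finitely many points where $|F_A|^2$ concentrates. The limiting connection has finite energy, so it extends over these points as an $L^2_1$ connection on a new bundle \cite{U2}. In a local Coulomb gauge it lies in every $L^p_1$, because $F^+$ is bounded. The limits of $\Phi$ and $w$ are bounded and of class $L^2_1$. So the equations hold weakly across the points, and elliptic regularity applies.

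The first Chern class is unchanged. Since $F^+$ does not concentrate, \eqref{cw} shows that the energy lost is $8\pi^2(l'-l)$. Thus $l'\ge l$, and equality means that there are no points of concentration. Finally, $w^*w$ and $w^*\Phi$ converge in $L^2$ by bounded convergence. So does $w^*\nabla_Aw$, because the identity $\|\nabla_Aw_{ij}\|^2=\langle\sigma_j(\phi_i)-w_{ij},w_{ij}\rangle$ shows that $\nabla_Aw$ loses no norm in the limit.
\end{proof}

\subsection*{The circle action}
Let the circle act by $(A,\phi_1,\phi_2)\mapsto(A,\phi_1,z\phi_2)$. It acts linearly on $\cH$ and $\cK$, with weights $0$ and $\pm1$, so that $\iota$ is equivariant and \eqref{pert} is preserved. Write $\cH=\cH_0\oplus\cH_1$ and $\cK=\cK_0\oplus\cK_1$, where the first summands are fixed and the second are complex spaces of weight one. Let $\iota_1$ be the component of $\iota$ in $\cH_1$, and put $\rho=|\iota_1|$.

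On full configurations the action is free where $\rho>0$ and trivial where $\rho=0$. In the second case there is a parallel automorphism of $E$ which fixes $\phi_1$ and negates $\phi_2$. The configuration is then \emph{split}: there is a parallel decomposition $E=L_1\oplus L_2$ with $\phi_i$ in $S^+\otimes L_i$. Its \emph{type} $y=c_1(L_1)=-c_1(L_2)$ satisfies $y^2=l\ge0$. If a sequence in Lemma~\ref{compact} is split, then its types are bounded and its curvature, being abelian, does not concentrate. So the type is locally constant on split solutions.

Let $B_y$ be the space of gauge classes of full split configurations of type $y$. It is open in the product of the spaces of irreducible Seiberg--Witten configurations for $c+2y$ and $c-2y$. Its complement, where $|\phi_1||\phi_2|\equiv0$, has infinite codimension. So $B_y$ has the weak homotopy type of $\CP^\infty\times\CP^\infty$.

By Lemmas~\ref{bound} and \ref{compact}, the solutions of $\cE=0$ form a compact subset of $\cH$. Choose a bounded, invariant, open neighbourhood $O$ of this set, whose closure lies in the region that defines fullness. For small $q$ there are no solutions on $\partial O$, so the solutions in $O$ form a compact set. Choose a small generic $a\in\cK_0$. The split solutions of type $y$ in $O$, for $q=a$, are then cut out transversely in $B_y$. They form a closed oriented manifold $F_y$, which is empty for all but finitely many $y$.

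\begin{lemma}\label{classes}
If $r$ was chosen large enough, then $[F_0]=\pm\SW(c)^2[\CP^k\times\CP^k]$ in $H_*(B_0;\Q)$, and $[F_y]=0$ in $H_*(B_y;\Q)$ for $y\ne0$.
\end{lemma}

\begin{proof}
For split configurations, the equations $\cE=0$ read
\[
D_{A_i}\phi_i=0,\qquad\Theta_{A_i}=(\phi_i\phi_i^*)_0-\bigl(r+\varepsilon|\phi_{3-i}|^2\bigr)\Omega\qquad(i=1,2).
\]
Decrease $\varepsilon$ to $0$. Here $|\mu|^2\ge\frac14|\Phi|^4$, so \eqref{weitz} gives $\frac34\|\mu\|^2\le rI+C_3\|\mu\|$, with $C_3$ independent of $r$, $\varepsilon$ and $y$. This bounds $\Phi$, so the solutions stay in a compact set. If one $\phi_i$ vanished identically, we should have $2r\le I\le\|\mu\|\le\frac43(r+C_3)$, which is false for large $r$. Hence $[F_y]$ is the product of the classes of the Seiberg--Witten moduli spaces for $c+2y$ and $c-2y$ at the parameter $r$.

For $y=0$, both factors are in the chamber that defines $\SW$. If $y\ne0$ and $y^2\ge0$, then one of $\pm y$ is forward; call it $y'$. The factor for $c-2y'$ is in that chamber too, and its class vanishes by our supposition.
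\end{proof}

The manifolds $F_y$ with $y^2>0$ can be limits of solutions whose curvature concentrates. To show that they contribute nothing, we shall make them bound inside a finite-dimensional family of equations. This avoids any need to describe their neighbourhoods by gluing.

\begin{lemma}\label{thicken}
Let $y\neq0$. There is a finite-dimensional subspace $V\subset\cK_0$ with the following property. Let $\cF\subset B_y\times V$ be the oriented manifold of transverse solutions $(b,v)$ of the split equations $\cE(b)=w\cdot(a+v)$. Then $F_y\times\{0\}$ is rationally null-homologous in $\cF$.
\end{lemma}

\begin{proof}
The points of $F_y$ are of class $L^2_5$, and the weak homotopy type of $B_y$ does not depend on the Sobolev exponent. By Lemma~\ref{classes}, there is a set $K\supset F_y$, compact in the $L^2_5$ topology, in which $[F_y]$ vanishes. For $b\in K$, put
\[
v_b=w^\dagger\cdot\bigl(\cE(b)-w\cdot a\bigr)\in\cK_0 .
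\]
This is continuous in $b$, vanishes on $F_y$, and satisfies $\cE(b)=w\cdot(a+v_b)$.

By compactness, some finite-dimensional $V_0\subset\cK_0$ spans the cokernel of the split linearization at every $(b,v_b)$. For a large enough finite-dimensional $V\supset V_0$, the orthogonal projection $\pi_Vv_b$ is uniformly close to $v_b$. The implicit function theorem, in the variables $B_y\times V_0$, corrects $(b,\pi_Vv_b)$ to a point of $\cF$. The correction is continuous in $b$ and trivial on $F_y$. So the inclusion of $F_y\times\{0\}$ in $\cF$ extends over $K$.
\end{proof}

\subsection*{Counting ends}
We now consider the solutions of \eqref{pert} for which
\begin{equation}\label{final}
q=a+\rho^2a'+P\iota_1,\qquad\lambda(\iota_1)=0 .
\end{equation}
Here $a'\in\cK_0$ is small, $P\colon\cH_1\to\cK_1$ is a small complex-linear Hilbert--Schmidt operator, and $\lambda\colon\cH_1\to\C^{4k-1}$ is bounded and complex-linear. These conditions are invariant under the circle, and the fixed solutions in $O$ are still the $F_y$. Since $P$ is compact, Lemma~\ref{compact} applies to any sequence of solutions which is bounded in $\cH$.

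At a full configuration with $\rho>0$, varying $(a',P,\lambda)$ varies $q$ and $\lambda(\iota_1)$ arbitrarily. By the Sard--Smale theorem, a generic choice makes all such solutions transverse, at every level. We arrange the same for the finitely many families in which $a$ is replaced by $a+v$, with $v$ ranging over a space $V$ from Lemma~\ref{thicken}. These solution spaces are oriented, by the complex structure of the Dirac operator and Donaldson's orientation theorem \cite{D}.

By \eqref{index}, the solutions of \eqref{final} with $\rho>0$ and level $l$, taken modulo the circle, form a manifold of dimension $1-4l$. So only $l=0$ occurs. For a small regular value $\delta$ of $\rho$, the part of this manifold in $O\cap\{\rho\ge\delta\}$ is a compact oriented $1$-manifold. Its boundary lies in small disjoint invariant neighbourhoods $O_y$ of the $F_y$. If $n_y$ is the signed number of boundary points in $O_y$, then $n_y$ is independent of the small value $\delta$, and
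\begin{equation}\label{sum}
\sum_y n_y=0 .
\end{equation}

\begin{lemma}\label{lower}
If $y\ne0$, then $n_y=0$.
\end{lemma}

\begin{proof}
Take $V$ and $\cF$ from Lemma~\ref{thicken}, and let $m=\dim V$. Form the space of full solutions of the family over $V$, modulo the circle, and delete the fixed points which are not in $\cF$. Call the result $Y$. Since $\cF$ is open in the fixed set, Lemma~\ref{compact} shows that $Y$ is locally compact. It contains $\cF=\rho^{-1}(0)$ as a closed subset.

The complement $Y\setminus\cF$ consists of an open, oriented $(m+1)$-manifold of level $0$, and a closed subset which is a locally finite union of manifolds of dimension at most $m-3$. We use rational \v Cech cohomology with compact supports. The closed subset does not affect $H_c^{m+1}$, so we have maps
\[
H_c^m(\cF)\xrightarrow{\ \partial\ }H_c^{m+1}(Y\setminus\cF)\xrightarrow{\ \int\ }\Q .
\]
Let $\tau\in H^m_c(\cF)$ be Poincar\'e dual to $F_y\times\{0\}$. By Lemma~\ref{thicken}, $\tau=0$.

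For small $\delta'$ and a small ball $D\subset V$ about $0$, consider the open subset of $Y$ where $\iota\in O_y$, $\rho<\delta'$ and $v\in D$. By Lemma~\ref{compact}, the map $(\rho,v)$ from this set to $[0,\delta')\times D$ is proper. The class $\tau$ is the pull-back of the generator of $H_c^m(\{0\}\times D)$, extended by zero. By naturality, $\partial\tau$ is the pull-back of the generator of $H_c^{m+1}((0,\delta')\times D)$, so $\int\partial\tau$ is the degree of $(\rho,v)$. The fibre over $(\delta,0)$ consists of regular points of level $0$, and counting them gives $\pm n_y$. Hence $n_y=0$.
\end{proof}

\begin{lemma}\label{top}
We have $\displaystyle n_0=\pm\frac{1}{4k-2}\binom{2k}{k}^2\SW(c)^2$.
\end{lemma}

\begin{proof}
The manifold $F_0$ has level $0$, so near it the topology is the Sobolev topology and the usual Kuranishi model applies. At a point of $F_0$, the action of $z$ is undone by the gauge transformation $\operatorname{diag}(1,z^{-1})$. The directions normal to $B_0$ are the $L_1$-component of $\phi_2$, the $L_2$-component of $\phi_1$, and the $1$-forms with values in $\operatorname{Hom}(L_2,L_1)$. Their weights are $1$, $-1$ and $1$. Up to a compact operator, the normal linearization is the sum of two Dirac operators and a twisted $d^*+d^+$. As the $L_i$ are topologically trivial, the complex indices are $k+1$, $k+1$ and $-2$.

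These operators depend only on the two connections, which range over an affine space in Coulomb gauge. So, with the complex structure of weight one, the normal index bundle is
\[
\cN=(k+1)\,\mathcal L_1+(k+1)\,\mathcal L_2^{-1}-2\,\mathcal L_1\mathcal L_2^{-1},
\]
where $\mathcal L_1$ and $\mathcal L_2$ are the two base-point line bundles on $B_0$.

The Kuranishi model writes $\cN|_{F_0}=\cN'-\cN''$. It presents the solutions of \eqref{final} near $F_0$ as the zeros of an equivariant section of $\cN''\oplus\C^{4k-1}$ on a neighbourhood of the zero section of $\cN'$. Therefore $n_0$ is, up to sign, the Euler number of $(\cN''\oplus\C^{4k-1})\otimes\mathcal O(1)$ on $\mathbb P(\cN')$. The sign is the same on all components, because $B_0$ is connected. Put $t_1=c_1(\mathcal L_1)$ and $t_2=-c_1(\mathcal L_2)$. Integration over the fibre gives
\[
n_0=\pm\int_{F_0}c(\cN)^{-1}=\pm\int_{F_0}\frac{(1+t_1+t_2)^2}{(1+t_1)^{k+1}(1+t_2)^{k+1}} .
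\]
By Lemma~\ref{classes}, this is $\pm\SW(c)^2$ times the coefficient of $t_1^kt_2^k$. Let $a_j$ be the coefficient of $t^j$ in $(1+t)^{-k-1}$. Then
\[
a_k=(-1)^k\binom{2k}{k},\qquad a_{k-1}=-\frac{a_k}2,\qquad a_{k-2}=\frac{k-1}{4k-2}\,a_k ,
\]
and the coefficient we want is
\[
a_k^2+4a_ka_{k-1}+2a_ka_{k-2}+2a_{k-1}^2=-\frac{a_k^2}{4k-2}.\qedhere
\]
\end{proof}

Equation \eqref{sum} and Lemmas~\ref{lower} and \ref{top} give $\SW(c)=0$. This proves Proposition~\ref{descent}.

\section{The definite case}

We turn to Theorem~\ref{main}. Identify $H_2(X)$ with the Euclidean lattice $\Z^2$, and put $N=\xi\cdot\xi$ and $n=N-4p$. Suppose, for a contradiction, that $n\ge50$.

Let the sphere have $p'$ negative double points. Blow up all the double points. This gives exceptional classes $e_i$, where $i\le p$ for the positive points and $p<i\le p+p'$ for the negative ones. The proper transform is an embedded sphere of square $n$. It meets each exceptional sphere twice, with equal signs if $i\le p$ and opposite signs otherwise. Blow up $n-1$ further points on it, with classes $f_1,\dots,f_{n-1}$. We obtain an embedded sphere
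\[
S=\xi-2\sum_{i\le p}e_i-\sum_{j<n}f_j,\qquad S^2=1 .
\]
Its tubular neighbourhood has boundary $S^3$. Replacing the neighbourhood by a ball gives a closed manifold $Z$ with $H_1(Z)=0$, $b^+(Z)=1$ and $H_2(Z)=S^\perp$. This is the step which requires genus zero.

To make the lattice symmetric, adjoin one more orthogonal generator $f_n$ of square $-1$, and put $T=S-f_n$. Then $T^2=0$ and $H_2(Z)=T^\perp/\Z T$. The characteristic classes of $Z$ are represented, uniquely modulo $2T$, by the vectors
\[
c=x-\sum\alpha_ie_i-\sum\beta_jf_j\in T^\perp
\]
with all coordinates odd. We call $x\in\Z^2$ the \emph{base} of $c$. Since $\sigma(Z)=2-p-p'-n$, we have
\begin{equation}\label{k}
8k(c)=|x|^2-10-\sum(\alpha_i^2-1)-\sum(\beta_j^2-1).
\end{equation}
The right side is unchanged when any multiple of $T$, even or odd, is added to $c$.

For $a\ne b$, the following classes are represented by embedded spheres in $Z$:
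\begin{equation}\label{spheres}
f_a-f_b,\qquad e_i-f_a-f_b\quad(i\le p),\qquad e_i-f_a+f_b\quad(i>p).
\end{equation}
When $a,b<n$, we obtain them by tubing exceptional spheres together along arcs in $S$, which cancels their intersections with $S$. The sphere $f_a$ meets the neighbourhood of $S$ in one fibre, whose boundary is unknotted in $S^3$. So it closes up in $Z$ to a sphere of class $f_a-S\equiv f_a-f_n$. Reflection in this $(-2)$-sphere is induced by a diffeomorphism and interchanges $f_a$ and $f_n$. This gives the remaining cases.

Let $u\in\mathbb R^2$ be a unit vector perpendicular to $\xi$. It defines a class of square $1$ in $H_2(Z;\mathbb R)$, and we choose its sign so that it is forward. Let $\cS$ be the set of vectors $c$ as above with $\SW(c)\ne0$. Call $c\cdot u=x\cdot u$ the \emph{height} of $c$. Heights lie in $N^{-1/2}\Z$. They are bounded below on $\cS$: the square $c^2$ is bounded below there, so $c\cdot u\to-\infty$ would force $c\cdot\omega\to-\infty$, contrary to (B). Call a base \emph{terminal} if it is congruent modulo $2\xi$ to a vector $x'$ with $|x'|^2=10$.

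\begin{lemma}\label{raise}
If an element of $\cS$ has a base $x$ which is not terminal, then some $c\in\cS$ with base $x$ has $k(c)>0$.
\end{lemma}

\begin{proof}
Let $\cS_x$ be the set of elements of $\cS$ with base in $x+2\Z\xi$. It is invariant under translation by $2T$, so if the conclusion fails, then $k=0$ on all of $\cS_x$. Let $c\in\cS_x$, and let $\Sigma$ be one of the classes \eqref{spheres} or its negative. We have $k(c+2\Sigma)-k(c)=\frac12(c\cdot\Sigma+\Sigma^2)$. So (C) shows that $c\cdot\Sigma\le|\Sigma^2|$, and that $c+2\Sigma\in\cS_x$ when equality holds. Thus
\[
|\beta_a-\beta_b|\le2,\qquad|\alpha_i-\beta_a-\beta_b|\le3\ \ (i\le p),\qquad|\alpha_i|+|\beta_a-\beta_b|\le3\ \ (i>p).
\]
If $|\alpha_i|=3$ for some $i>p$, then $\beta_a=\beta_b$, and the equality case produces an element of $\cS_x$ with $|\beta_a-\beta_b|=4$. This is impossible. So $\alpha_i=\pm1$ for $i>p$, throughout $\cS_x$.

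Suppose that for some $c\in\cS_x$ the $\beta_j$ take two values, each at least twice. After translating by a multiple of $2T$, these values are $\pm1$. The second inequality then gives $\alpha_i=\pm1$ for $i\le p$. By \eqref{k} the base has square $10$, so $x$ is terminal, contrary to hypothesis.

Hence, for each $c\in\cS_x$, at least $n-1$ of the $\beta_j$ have a common value $\beta$, and $|\alpha_i-2\beta|\le3$ for $i\le p$. Equality here would produce an element of $\cS_x$ of the kind just excluded. So $\alpha_i-2\beta=\pm1$ for all $i\le p$. Applying \eqref{k} to $c-\beta T$ now gives $8k(c)\ge n-14>0$, a contradiction.
\end{proof}

The next lemma says that a step of small height cannot move the base far in the direction of $\xi$.

\begin{lemma}\label{cone}
Let $y\in H_2(Z)$ satisfy $y^2\ge0$. Represent it in $T^\perp$ by a vector whose component in $\Z^2$ is $hu+\theta\xi$, with $|\theta|\le\frac12$. Then $|\theta|\le2h^2/n$.
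\end{lemma}

\begin{proof}
We may assume that $\theta\ge0$. Write $y=hu+\theta\xi-\sum\gamma_ie_i-\sum\delta_jf_j$, and put $Q=\sum\gamma_i^2+\sum\delta_j^2$. The conditions $y^2\ge0$ and $y\cdot T=0$ say that
\[
Q\le h^2+\theta^2N,\qquad\theta N=2\sum_{i\le p}\gamma_i+\sum\delta_j .
\]
Every integer $\gamma$ satisfies $\gamma\le\gamma^2$ and $2\gamma\le\gamma^2+1$. So $Q\ge\frac12\theta N$ and $Q\ge\theta N-p$. Adding these with the weights $1-2\theta$ and $2\theta$ gives $Q\ge\theta^2N+\frac12\theta n$. Hence $h^2\ge\frac12\theta n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first find an element of $\cS$ whose base is close to $\pm\xi$. Choose $z\in\{0,\pm1\}^2$ so that $\xi+z$ has odd coordinates and $|z\cdot u|\le1$. (If both entries of $z$ are non-zero, one of $(1,1)$ and $(1,-1)$ will do.) The integer $z\cdot\xi$ is even. Put $J=|z\cdot\xi|$.

Choose signs $\alpha_i'=\pm1$ so that the remainder $z\cdot\xi-2\sum_{i\le p}\alpha_i'$ has absolute value at most $\max(2,J-2p)$. Write this remainder as a sum of as few terms $\beta_j'=\pm2$ as possible. Then $\sum\beta_j'^2\le\max(4,2J-4p)$, and therefore
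\[
|z|^2-10+n-\sum\beta_j'^2\ \ge\ \min\bigl(n-14,\ N-2J+|z|^2-10\bigr)>0 ,
\]
since $N-2J+|z|^2\ge(\sqrt N-|z|)^2>10$. In particular there are fewer than $n$ terms, and we set the other $\beta'_j$ equal to $0$. The vector
\[
c=T+z-\sum\alpha'_ie_i-\sum\beta'_jf_j
\]
is orthogonal to $T$ and has odd coordinates. Applying \eqref{k} to $c-T$ shows that $k(c)>0$. By (A), one of $\pm c$ lies in $\cS$. Its base $x_0=\pm(\xi+z)$ has height at most $1$, and $x_0\cdot\xi/N$ is within $\sqrt{2/N}$ of an odd integer.

Now we descend. If $x_\nu$ is the base of an element of $\cS$ and is not terminal, apply Lemma~\ref{raise} and then Proposition~\ref{descent}. This gives an element of $\cS$ with base
\[
x_{\nu+1}=x_\nu-2h_\nu u-2\theta_\nu\xi,\qquad h_\nu>0,\qquad|\theta_\nu|\le2h_\nu^2/n .
\]
Here $h_\nu>0$ because the step is forward, and the last inequality is Lemma~\ref{cone}. The heights are discrete and bounded below, so the process reaches a terminal base $x$. Its height is at least $-\sqrt{10}$, and $x\cdot\xi/N$ is within $\sqrt{10/N}$ of an even integer. It follows that $\sum2h_\nu\le1+\sqrt{10}$, and that
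\[
1-\frac{\sqrt2+\sqrt{10}}{\sqrt N}\le\sum2|\theta_\nu|\le\frac1n\sum(2h_\nu)^2\le\frac{(1+\sqrt{10})^2}{n}.
\]
Since $N\ge n\ge50$, we conclude that
\[
1\le\frac{\sqrt2+\sqrt{10}}{\sqrt{50}}+\frac{(1+\sqrt{10})^2}{50}<0.648+0.347 ,
\]
which is false. So $n\le49$, as the theorem asserts.
\end{proof}

\begin{thebibliography}{99}

\bibitem{D} S. K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and $4$-manifold topology}, J. Differential Geom. \textbf{26} (1987).

\bibitem{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford Univ. Press, 1990.

\bibitem{DL} J. G. Dorfmeister and T.-J. Li, \emph{The minimal genus problem}, arXiv:2303.03257.

\bibitem{FL} P. M. N. Feehan and T. G. Leness, \emph{$PU(2)$ monopoles and links of top-level Seiberg--Witten moduli spaces}, J. Reine Angew. Math. \textbf{538} (2001).

\bibitem{FS} R. Fintushel and R. J. Stern, \emph{Immersed spheres in $4$-manifolds and the immersed Thom conjecture}, Turkish J. Math. \textbf{19} (1995).

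\bibitem{HW} A. Haydys and T. Walpuski, \emph{A compactness theorem for the Seiberg--Witten equation with multiple spinors in dimension three}, Geom. Funct. Anal. \textbf{25} (2015).

\bibitem{HLW} He, Li and Wang, \emph{The Seiberg--Witten simple type conjecture}, arXiv:2612.19395.

\bibitem{HS} W. C. Hsiang and R. H. Szczarba, \emph{On embedding surfaces in four-manifolds}, Proc. Sympos. Pure Math. \textbf{22} (1971).

\bibitem{K} P. B. Kronheimer, \emph{The genus-minimizing property of algebraic curves}, Bull. Amer. Math. Soc. \textbf{29} (1993), 63--69.

\bibitem{KM} P. B. Kronheimer and T. S. Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. \textbf{1} (1994).

\bibitem{LW} R. Lee and D. M. Wilczy\'nski, \emph{Locally flat $2$-spheres in simply connected $4$-manifolds}, Comment. Math. Helv. \textbf{65} (1990).

\bibitem{MMRS} M. Marengon, A. N. Miller, A. Ray and A. I. Stipsicz, \emph{A note on surfaces in $\CP^2$ and $\CP^2\#\CP^2$}, arXiv:2210.12486.

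\bibitem{M} J. W. Morgan, \emph{The Seiberg--Witten equations and applications to the topology of smooth four-manifolds}, Princeton Univ. Press, 1996.

\bibitem{OP} D. Oprea and R. Pandharipande, \emph{Quot schemes of curves and surfaces: virtual classes, integrals, Euler characteristics}, Geom. Topol. \textbf{25} (2021).

\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{The symplectic Thom conjecture}, Ann. of Math. \textbf{151} (2000).

\bibitem{PT} V. Pidstrigach and A. Tyurin, \emph{Localisation of the Donaldson's invariants along Seiberg--Witten classes}, arXiv:dg-ga/9507004.

\bibitem{R} V. A. Rokhlin, \emph{Two-dimensional submanifolds of four-dimensional manifolds}, Funct. Anal. Appl. \textbf{5} (1971).

\bibitem{S} S. Strle, \emph{Bounds on genus and geometric intersections from cylindrical end moduli spaces}, J. Differential Geom. \textbf{65} (2003).

\bibitem{T} C. H. Taubes, \emph{On the behavior of sequences of solutions to $U(1)$ Seiberg--Witten systems in dimension $4$}, arXiv:1610.07163.

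\bibitem{U1} K. K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982).

\bibitem{U2} K. K. Uhlenbeck, \emph{The Chern classes of Sobolev connections}, Comm. Math. Phys. \textbf{101} (1985).

\end{thebibliography}

\end{document}
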